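\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fP}{\mathfrak P}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

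\title[Instability in analytic magnetic fields]{Instability of a particle at rest\\ in every analytic magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all zero-speed equilibria of the Newton--Lorentz equation $\ddot x=\dot x\times B(x)$ in $\R^3$ are Lyapunov unstable when $B$ is real-analytic. Nothing is assumed about the zero set or the divergence of $B$; Enciso and Peralta-Salas had treated isolated zeros. The result holds for analytic magnetic systems in every odd dimension, and it fails in every even dimension. The same method extends Brunella's theorem on isolated zeros of analytic vector fields from dimension three to all odd dimensions.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

This paper concerns the Lyapunov stability of a charged particle that sits at rest in a magnetic field. Let $B$ be a vector field defined near the origin of $\R^3$, not necessarily divergence-free. For unit mass and charge, the motion is governed by the Newton--Lorentz equation
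\begin{equation}
  \ddot x=\dot x\times B(x).
  \label{eq:NL}
\end{equation}
The speed $\abs{\dot x}$ is constant along solutions, and every pair $(p,0)$ is an equilibrium. We place $p$ at the origin.

\begin{definition*}
The equilibrium $(0,0)$ is \emph{Lyapunov unstable} if some sphere $\{\abs x=r\}$, $r>0$, is reached in positive time by solutions whose initial data are arbitrarily close to $(0,0)$.
\end{definition*}

Enciso and Peralta-Salas~\cite{EPS} proved instability when $B(0)\neq0$, and when $B$ is real-analytic with an isolated zero at the origin. They also constructed a $C^\infty$ field for which $(0,0)$ is stable. This leaves the analytic fields that vanish on curves or surfaces through the origin. Our first result settles all of them.

\begin{theorem}
\label{thm:three}
If $B$ is real-analytic near $0\in\R^3$, then the equilibrium $(0,0)$ of \eqref{eq:NL} is Lyapunov unstable.
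\end{theorem}

The escaping particles of~\cite{EPS} follow field lines that leave a fixed neighborhood of the origin. When the zero is not isolated there may be no such lines, as the field $(-x_2,x_1,0)$ shows. Our argument does not use field lines, and the only property of the dimension that it needs is its parity. Theorem~\ref{thm:three} is the case $\Omega(x)u=u\times B(x)$ of the following statement.

\begin{theorem}
\label{thm:odd}
Let $n\ge3$ be odd. Near $0\in\R^n$, consider a real-analytic Riemannian metric and a real-analytic field $\Omega$ of endomorphisms that are skew for this metric. Then there is $r>0$ such that, for every $0<\delta<r$, the equation
\begin{equation}
  \nabla_{\dot x}\dot x=\Omega(x)\dot x
  \label{eq:general}
\end{equation}
has a solution of speed less than $\delta$ along which $\abs x$ increases strictly from $\delta$ to $r$.
\end{theorem}

Analyticity cannot be weakened to smoothness, by the example of~\cite{EPS}. Nor can $n$ be even: for the Euclidean metric and a constant invertible $\Omega$, both $\abs{\dot x}$ and $x-\Omega^{-1}\dot x$ are conserved, so $(0,0)$ is stable.

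The idea of the proof, given in Section~\ref{sec:instability}, is to look for a trajectory along which no analytic function oscillates. Given finitely many analytic functions, resolution of singularities provides, at each point, a convex set of directions in which they all vary like powers of $\abs x$. Even-dimensional spheres have nonzero Euler characteristic, so on each small sphere the Newton--Lorentz vector field points in such a direction somewhere. An ultraproduct of these points solves the equations of motion in an abstract ordered differential field. In Section~\ref{sec:realization} we turn this solution into real ones. That step rests on the asymptotic differential algebra of Aschenbrenner, van den Dries and van der Hoeven~\cite{ADH}, and on a theorem of Scanlon~\cite{Scanlon} and Hakobyan~\cite{Hakobyan}. The proof gives no bound for $r$ or for the escape time.

The method also applies to first-order equations.

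\begin{theorem}
\label{thm:brunella}
Let $n\ge3$ be odd, and let $Y$ be a real-analytic vector field with an isolated zero at $0\in\R^n$. Then a nonconstant integral curve of $Y$ tends to $0$ as $t\to+\infty$ or as $t\to-\infty$.
\end{theorem}

For $n=3$ this is the theorem of Brunella~\cite{Brunella} on which~\cite{EPS} relies; his proof also combines desingularization with an index argument. Kozlov and Treshchev~\cite{KT} studied the corresponding instability conjecture for fields with an invariant measure in odd dimension, and showed that it fails for smooth fields. We know of no earlier proof of Theorem~\ref{thm:brunella} for $n\ge5$.

Apart from~\cite{EPS}, the closest result to Theorem~\ref{thm:three} is a criterion of Burgos and Paternain~\cite{BP}, which applies under the integrability condition $B\cdot\operatorname{curl}B=0$. Systems with both a potential and a gyroscopic force were studied by Bolotin and Negrini~\cite{BN} and by Burgos~\cite{Burgos}. For $\ddot x=-\nabla U(x)$ with $U$ analytic, a recent preprint of Yuan~\cite{Yuan} proves instability at every critical point that is not a minimum. It too passes from a formal solution to a real one, but the formal solution comes from minimization, and there is no magnetic force and no small parameter.

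\section{Lyapunov instability in odd dimension}
\label{sec:instability}

We first describe the fields in which the equations will be solved and state the realization theorem. We then construct a solution in such a field and deduce Theorems~\ref{thm:odd} and~\ref{thm:brunella}.

Write $a^\dagger:=a'/a$ in any differential field. A \emph{pre-$H$-field}~\cite[Section~10.5]{ADH} is an ordered differential field with a convex valuation ring $\cO_0$, of maximal ideal $\fm_0$, such that
\begin{equation}
  g^\dagger<0\quad\text{and}\quad f'/g^\dagger\in\fm_0
  \qquad\text{for all } f\in\cO_0,\ 0\ne g\in\fm_0 .
  \label{eq:preH}
\end{equation}
The model is a Hardy field, that is, a differential field of germs of real functions at $+\infty$, with $\cO_0$ the ring of bounded germs.

Let $K$ be an ordered differential field containing $\R(s)$, where the real numbers are constants, $s'=1$ and $s>\R$. Let $\cO$ be the valuation ring of the elements bounded in absolute value by some power of $s$. The elements of its maximal ideal $\fm$ are called \emph{flat}.

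\begin{definition*}
The field $K$ is \emph{tame} if:
\begin{enumerate}[label=(T\arabic*)]
\item $a^\dagger\in\cO$ for all $a\neq0$, so that the derivation descends to $\cO/\fm$;
\item $\cO/\fm$ is a pre-$H$-field for some valuation ring that does not contain $s$;
\item the value group of $\cO$ has finite rational rank.
\end{enumerate}
\end{definition*}

In the application, $s$ is $\abs x^{-2}$ and the speed is a flat constant.

\begin{remark}
\label{rem:descend}
Suppose that the derivation preserves $\cO$ and $\fm$. Then (T2) holds as soon as there is a convex subring $\cO_0\not\ni s$ of $K$ for which \eqref{eq:preH} is true whenever $f$ and $g$ are units of $\cO$. Indeed, $f=1/s$ gives $\abs{g^\dagger}>s^{-2}$, so $g^\dagger$ is not flat and \eqref{eq:preH} passes to $\cO/\fm$.
\end{remark}

Let $A:=\R\{x_1,\dots,x_n\}$ be the ring of convergent power series. For a tuple of variables $z$, we write $A[z]$ for the polynomials over $A$ in the components of $z$ other than $x$. A \emph{system} in the unknowns $z=(x,s,y_1,\dots,y_l)$ is a finite list of conditions
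\[
  P(z,z')=0\quad\text{or}\quad P(z,z')>0,\qquad P\in A[z,z'].
\]
The list is always understood to contain $s'=1$, $s>0$, and $s\abs x^2<c$ for some real $c$. A \emph{solution in $K$} consists of elements $y_i\in K$ and an $\R$-algebra homomorphism $A\to K$, $f\mapsto f(x)$, which obey the chain rule $f(x)'=\sum_i\partial_if(x)\,x_i'$ and satisfy the conditions, with $s$ the given element of $K$. A \emph{real solution} is a $C^1$ map $z(\tau)$ that satisfies the conditions and has $s(\tau)=\tau$.

\begin{theorem}
\label{thm:realization}
If a system has a solution in a tame field $K$, then there is $T_0$ such that it has a real solution on $[T_0,T]$ for every $T>T_0$. If $K$ has no nonzero flat elements, there is a real solution on $[T_0,\infty)$.
\end{theorem}

The proof occupies Section~\ref{sec:realization}. We now construct solutions in tame fields.

Let $n\ge3$ be odd and let $S\subset\R^n$ be either the unit sphere or $\{0\}$. We use coordinates $(x,V,\eps)$ on $\cP:=\R^n\times S\times\R$ and set $\sigma:=\abs x^2$. A \emph{test set} is a finite set $\cF\subset A[V,\eps]$ that contains $1$, $\sigma$ and all the coordinates, and is invariant under $V\mapsto-V$. Put $N:=\#\cF$. Given $C>0$, a vector $\cE$ tangent to $\cP$, at a point with $0<\sigma<1$, is \emph{admissible} if $\cE\eps=0$ and, for all $f,g\in\cF$,
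\begin{align}
  \abs{\cE f}&\le C\abs{\log\sigma}\,\abs f,
  \label{eq:adm1}\\
  \Bigl|\frac{\cE f}f-\frac{\cE g}g-\log\Bigl|\frac fg\Bigr|\Bigr|&\le C
  \qquad\text{if } fg\neq0\text{ and }\sigma^N<\abs{f/g}<\sigma^{-N}.
  \label{eq:adm2}
\end{align}
To motivate \eqref{eq:adm2}, note that the derivative of a power $\sigma^a$ with respect to $\log\log(1/\sigma)$ is $\sigma^a\log\sigma^a$. Taking $f=\sigma$ and $g=1$ we see that, for small $\sigma$,
\begin{equation}
  -\cE\sigma\ge\tfrac12\sigma\abs{\log\sigma}.
  \label{eq:transverse}
\end{equation}

\begin{lemma}
\label{lem:admissible}
For every test set there are $C\ge N$ and $N_1\ge2$ such that an admissible vector exists at each point where $\sigma>0$ is small enough and $0<\eps\le\sigma^{N_1}$.
\end{lemma}

\begin{proof}
Discard the functions that vanish identically on $\cP$. Apply resolution of singularities to the product of the remaining ones and of their nonzero differences~\cite[Theorem~4.4 and Lemma~4.7]{BM}. We obtain finitely many analytic maps $\pi$ from closed cubes contained in $\{\abs{u_i}\le1/2\}$, whose images cover a neighborhood of $\{0\}\times S\times\{0\}$, such that
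\[
  f\circ\pi=u^{\alpha(f)}U_f(u),\qquad U_f\text{ nowhere zero}.
\]
Moreover, in each cube any two exponents $\alpha(f),\alpha(g)$ are comparable componentwise. Using small cubes, we may assume $\abs{u_i\partial_iU_f/U_f}\le1/2$.

Write the given point as $\pi(u)$. If $N_1$ is large and $\sigma$ is small, there is an index $j$ with $\alpha_j(\eps)>0$ and $\abs{u_j}<\sigma^{N+1}$. Set $\cE:=d\pi\bigl(\sum_i\ell_iu_i\partial_i\bigr)$, so that
\[
  \cE f=f\sum_i\ell_i\Bigl(\alpha_i(f)+\frac{u_i\partial_iU_f}{U_f}\Bigr).
\]
For $i\ne j$, take $\ell_i:=\log\abs{u_i}$ if $\abs{u_i}\ge\sigma^{N+1}$, and $\ell_i:=0$ otherwise. Then determine $\ell_j$ from $\cE\eps=0$; its coefficient in $\cE\eps/\eps$ is at least $1/2$. For every $i$ we have $\ell_i=O(\abs{\log\sigma})$ and $\ell_iu_i=O(1)$. The first bound gives \eqref{eq:adm1}.

For \eqref{eq:adm2} we may assume $\alpha(f)\ge\alpha(g)$. If $\alpha_i(f)>\alpha_i(g)$, then $\sigma^N<\abs{f/g}=O(\abs{u_i})$. Hence $\abs{u_i}\ge\sigma^{N+1}$ and $\ell_i=\log\abs{u_i}$. Therefore
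\[
  \frac{\cE f}f-\frac{\cE g}g
  =\sum_i\bigl(\alpha_i(f)-\alpha_i(g)\bigr)\ell_i+O(1)
  =\log\Bigl|\frac fg\Bigr|+O(1).\qedhere
\]
\end{proof}

From now on, admissibility refers to this constant $C=C(\cF)$. The next lemma is the only place where the parity of $n$ matters.

\begin{lemma}
\label{lem:euler}
Let $\cN:=\{\sigma=\sigma_0,\ \eps=\sigma_0^{N_1}\}\subset\cP$, with $\sigma_0>0$ small. Let $\cX$ be a continuous vector field on $\cP$, defined along $\cN$, with no zeros and with $\cX\eps=0$. Then, at some point of $\cN$, $\cX$ is a nonzero multiple of an admissible vector.
\end{lemma}

\begin{proof}
The admissible vectors at $p\in\cN$ form a nonempty convex set. These sets are uniformly bounded, by \eqref{eq:adm1} for the coordinates. Their graph is closed, because the hypothesis in \eqref{eq:adm2} is an open condition. The same properties hold for
\[
  W(p):=\{(\cE\sigma)\cX-(\cX\sigma)\cE:\ \cE\text{ admissible at }p\}\subset T_p\cN .
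\]
Suppose that no $W(p)$ contains $0$. By separation, each point has a neighborhood with a continuous tangent field $\theta$ such that $\theta(p)\cdot W>0$ for all $W\in W(p)$. A partition of unity yields such a field on all of $\cN$, and it has no zeros. This is impossible, since $\cN\simeq S^{n-1}\times S$ has Euler characteristic $2$ or $4$. Thus $(\cE\sigma)\cX=(\cX\sigma)\cE$ at some point, and $\cE\sigma\ne0$ by \eqref{eq:transverse}.
\end{proof}

\begin{proposition}
\label{prop:tame}
Let $\cX$ be a vector field on $\cP$ with components in $A[V,\eps]$, and let $\varphi\in A[V,\eps]$. Suppose that for every test set there are points with $\sigma$ arbitrarily small, $0<\eps<\sigma$ and $\varphi>0$, at which $\cX$ is a nonzero multiple of an admissible vector. Then the system
\begin{equation}
  (x,V,\eps)'=\kappa\,\cX,\qquad s\abs x^2=1,\qquad V\in S,\qquad 0<s\eps<1,\qquad\varphi>0
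  \label{eq:system}
\end{equation}
in the unknowns $(x,s,V,\eps,\kappa)$ has a solution in a tame field.
\end{proposition}

\begin{proof}
Let $\exp_j$ be the $j$-th iterate of the exponential. For each test set choose such a point, with $1/\sigma>\exp_N(C)$, and the corresponding vector $\cE$. Take an ultrafilter on the test sets that contains $\{\cF:f\in\cF\}$ for every $f\in A[V,\eps]$, and let $\R^*$ be the associated ultrapower of $\R$. We regard $N$ and $C$ as infinite elements of $\R^*$.

Evaluation at the chosen points is a homomorphism $A[V,\eps]\to\R^*$. Let $K\subset\R^*$ be the fraction field of its image, and put $s:=1/\sigma$. By \eqref{eq:adm1}, the derivation $f\mapsto\cE f$ vanishes on the kernel, so it induces a derivation $K\to\R^*$. By \eqref{eq:transverse}, $\cE s\ge\frac12s\log s$. Define
\[
  a':=\frac{\cE a}{\cE s}=\frac{\cX a}{\cX s}.
\]
The second expression shows that $a'\in K$. The chain rule holds, and so does \eqref{eq:system}, with $\kappa=1/\cX s$.

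It remains to see that $K$ is tame. Write $a\in K^\times$ as $f/g$. Then \eqref{eq:adm1} gives $\abs{a^\dagger}\le4C/s\le1$, which proves (T1). If $a$ is a unit of $\cO$, then \eqref{eq:adm2} applies because $N$ is infinite, and
\begin{equation}
  \abs{\cE a/a-\log\abs a}\le C.
  \label{eq:log}
\end{equation}
Let $\cO_0$ consist of the $a\in K$ with $\abs a\le\exp_j(C)$ for some $j\in\N$. This is a convex subring, and $s\notin\cO_0$. Let $f\in\cO_0$ and $g\in\fm_0$ be units of $\cO$. By \eqref{eq:log}, $\abs{\cE f}\le\exp_j(C)$ for some $j$, whereas $-\cE g/g>\exp_j(C)$ for all $j$. This gives \eqref{eq:preH}, and (T2) follows from Remark~\ref{rem:descend}.

Finally, $K$ is the fraction field of a Noetherian ring contained in $\cO$, namely the image of $A[V,\eps]$. A valuation centered on a Noetherian local domain has finite rational rank, by Abhyankar's inequality~\cite{Abhyankar}. This is (T3).
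\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Let the columns of $G(x)$ be an analytic orthonormal frame, and write $\dot x=\eps G(x)V$, where $\eps$ is the speed and $V\in S:=S^{n-1}$. Then \eqref{eq:general} is the vector field $\cX_1$ in the family
\[
  \cX_\mu:\qquad\dot x=\eps G(x)V,\qquad
  \dot V=\eps\,\Theta(x)(V,V)+\mu\,\Omega(x)V,\qquad\dot\eps=0 .
\]
Here $\Omega$ is written in the frame, and the connection term $\Theta$ is analytic in $x$ and quadratic in $V$. Each $\cX_\mu$ is tangent to $\cP$ and has no zeros where $\eps>0$. The involution $V\mapsto-V$ maps $\cX_{-1}$ to $-\cX_1$ and preserves admissibility.

We check the hypothesis of Proposition~\ref{prop:tame} for $\cX_1$ and $\varphi:=x\cdot G(x)V$. Fix a test set. By \eqref{eq:adm1} and \eqref{eq:transverse}, admissible vectors satisfy
\[
  \abs{x\cdot\cE x}\ge\frac{\abs x\abs{\cE x}}{4C}.
\]
Choose a continuous function $\mu$ on $\cN$ that equals the sign of $\varphi$ wherever $\abs\varphi\ge\abs x\abs{GV}/(4C)$, and apply Lemma~\ref{lem:euler} to $\cX_\mu$. At the resulting point $GV$ is parallel to $\cE x$, so $\mu=\operatorname{sign}\varphi=\pm1$. If the sign is negative, apply the involution. In both cases we obtain a point with $\varphi>0$ at which $\cX_1$ is a nonzero multiple of an admissible vector.

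By Proposition~\ref{prop:tame} and Theorem~\ref{thm:realization}, the system \eqref{eq:system} has a real solution on $[T_0,T]$ for every $T>T_0$, and we may assume $T_0>1$. Along it, $\eps$ is a constant less than $1/T$, and
\[
  2\kappa\eps\varphi=(\abs x^2)'=-\tau^{-2},
\]
so $\kappa<0$. Traversed backwards, this curve is therefore a reparametrized orbit of $\cX_1$ on which $\abs x$ increases strictly from $T^{-1/2}$ to $T_0^{-1/2}$. Take $r:=T_0^{-1/2}$ and $T:=\delta^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brunella}]
Take $S=\{0\}$ and $\cX=(Y,0,0)$. By the {\L}ojasiewicz inequality there is $m$ such that $\varphi:=\abs Y^2-\sigma^m$ is positive for small $x\ne0$. Lemma~\ref{lem:euler} and Proposition~\ref{prop:tame} give a solution of \eqref{eq:system} in a tame field. Since $x'\in\cO^n$ and $\abs Y^2>s^{-m}$, we have $\kappa\in\cO$. Thus the system $x'=\kappa Y(x)$, $s\abs x^2=1$ has a solution in $\cO/\fm$, which is tame and has no nonzero flat elements. Theorem~\ref{thm:realization} provides a real solution on a half-line. There $\abs x^2=1/\tau$, so $\kappa$ never vanishes, and $x(\tau)$ is a reparametrized integral curve of $Y$ tending to $0$. By uniqueness of solutions, it takes infinite time to do so.
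\end{proof}

\section{From solutions in tame fields to real solutions}
\label{sec:realization}

To prove Theorem~\ref{thm:realization}, we construct very accurate approximate real solutions and then correct them. The correction requires control of the linearized equation. We obtain it from a quadratic Lyapunov form, which solves a linear differential equation and can be produced together with the approximate solution. The approximations come from a Hardy field when there are no flat elements, and from an induction on the rational rank in general. There are four steps.

\subsubsection*{Step 1: Regular form of a system}

We first replace an arbitrary system by an explicit differential equation with a nondegenerate constraint. Subscripts $p$, $q$, $Z$ denote Jacobian matrices.

\begin{lemma}
\label{lem:regular}
Let $z$ be a solution of a system $\Sigma$ in $K$. There are tuples $Z=(p,q)$ and $\omega$ in $K$, with $Z$ containing $z$, and tuples $F$ in $A[Z,\omega]$ and $g$, $(h_i)$ in $A[Z]$, such that
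\begin{equation}
  p'=F(Z,\omega),\qquad g(Z)=0,\qquad h_i(Z)>0 .
  \label{eq:regular}
\end{equation}
The matrix $g_q$ is square and $h_1=(\det g_q)^2$. Moreover, there is $0<\rho<1$ such that any real $C^1$ functions $Z,\omega$ satisfying \eqref{eq:regular} and $\abs x<\rho$ also satisfy all the conditions of $\Sigma$.
\end{lemma}

\begin{proof}
Let $K_j$ be the field generated by the image of $A$ and by $z,\dots,z^{(j)}$. For $j\ge1$, choose among the components of $z^{(j)}$ a transcendence basis of $K_j$ over $K_{j-1}$, and let $\omega$ be its derivative. Differentiating the minimal polynomials of the other components, we see that $z^{(j+1)}$ is an affine function of $\omega$ with coefficients in $K_j$. Hence the transcendence degree of $K_j$ over $K_{j-1}$ is nonincreasing. Fix $j$ from which on it is constant. Then $\omega,\omega',\omega'',\dots$ are algebraically independent over $K_j$.

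Let $Z$ consist of $z,\dots,z^{(j)}$ and the inverse of a common denominator of those coefficients. Then $Z'=\widetilde F(Z,\omega)$, where $\widetilde F$ has components in $A[Z,\omega]$, and the block of $\widetilde F$ corresponding to $z$ is the block $z'$ of $Z$.

Let $\fP\subset A[Z]$ be the prime ideal of relations satisfied by $Z$. By the Jacobian criterion there are a tuple $g$ in $\fP$, an element $h\notin\fP$ and a splitting $Z=(p,q)$ with
\[
  h\fP\subset(g),\qquad\det g_q\notin\fP .
\]
For prime ideals of $A$ this is standard~\cite[Section~30]{Matsumura}; the other variables are adjoined one at a time, adding a minimal polynomial whenever one is algebraic. Let $F$ be the $p$-part of $\widetilde F$. Let the $h_i$ be $(\det g_q)^2$, $h^2$ and the functions that $\Sigma$ requires to be positive.

Differentiating $g(Z)=0$ and using the independence of $\omega$, we find that the coefficients of $g_Z\widetilde F$, as a polynomial in $\omega$, lie in $\fP$. Choose $\rho$ so that the finitely many series involved here converge near $\{\abs x\le\rho\}$. Any other solution of \eqref{eq:regular} annihilates the generators of $\fP$, since $h\neq0$ on it. It therefore satisfies $g_Z(Z'-\widetilde F)=0$, and then $Z'=\widetilde F$ because $g_q$ is invertible. The equations of $\Sigma$ belong to $\fP$, so they hold as well.
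\end{proof}

\subsubsection*{Step 2: Correcting approximate solutions}

After eliminating $q$, the linearization of \eqref{eq:regular} has the matrix
\[
  M(Z,\omega):=F_p-F_q\,g_q^{-1}g_p .
\]
The following lemma, proved in Appendix~\ref{sec:correction}, will be applied with $\lambda(\tau)=\tau$ and with $\lambda$ a large constant. Note that the form $Q$ need not be definite.

\begin{lemma}
\label{lem:correction}
Given \eqref{eq:regular} and $m\in\N$, there are $\nu,N\in\N$ and $\lambda_0$ with the following property. Let $J$ be a closed interval of length at least $1$, possibly a half-line, and let $\lambda\ge\lambda_0$ be a $C^1$ function on $J$ with $\abs{\lambda'}\le\lambda$ and $\int_J\lambda^{-2}\le1$. Let $Z_0,\omega,Q$ be $C^1$ on $J$, with $Q$ a symmetric matrix and $\abs{x_0}\le\rho/2$. Suppose that
\begin{gather}
  \abs{Z_0}+\abs\omega\le\lambda^m,\qquad h_i(Z_0)\ge\lambda^{-m},\qquad
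  \abs{p_0'-F(Z_0,\omega)}+\abs{g(Z_0)}\le\lambda^{-N},
  \label{eq:approx}\\
  \abs Q\le\lambda^{m-2\nu},\qquad
  \abs{Q'-MQ-QM^T-\lambda^{-2\nu}\Id}\le\tfrac12\lambda^{-2\nu},
  \label{eq:lyapunov}
\end{gather}
where $M=M(Z_0,\omega)$. Then \eqref{eq:regular} has a $C^1$ solution $Z$ on $J$, with the same $\omega$ and with $\abs{Z-Z_0}<\rho/2$.
\end{lemma}

To find $Q$ we use the cyclic vector theorem~\cite{Katz}. Over a differential field of characteristic zero with nonzero derivation, a linear system $y'=By+f$ is equivalent to
\begin{equation}
  L\xi=\Lambda_0f,\qquad y=\Lambda_1\xi+\Lambda_2f ,
  \label{eq:cyclic}
\end{equation}
where $\xi$ is a scalar, $L$ is monic, and the linear differential operators $L,\Lambda_i$ depend only on the matrix $B$.

\subsubsection*{Step 3: Fields without flat elements}

Here we use the class of \emph{$H$-closed fields}. These are real closed pre-$H$-fields, and we need only the following facts about them.

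\begin{theorem}[Aschenbrenner, van den Dries, van der Hoeven]
\label{thm:Hclosed}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every pre-$H$-field embeds in an $H$-closed field.
\item If $P$ is a differential polynomial in one unknown over an $H$-closed field and $P(a)P(b)<0$, then $P$ has a zero between $a$ and $b$.
\item Any two $H$-closed fields that contain $\R(s)$, with $\R$ consisting of constants, $s'=1$ and $s>\cO_0$, satisfy the same first-order sentences with parameters in $\R(s)$.
\item Some Hardy field containing $\R(s)$, with $s$ the germ of the identity, is $H$-closed.
\end{enumerate}
\end{theorem}

Part (i) is in~\cite[Section~10.5 and Chapter~14]{ADH}, and (ii) is in~\cite{ADHivp}. Part (iii) is the quantifier elimination theorem~\cite[Theorem~16.0.1]{ADH}, combined with the uniqueness of the $\Lambda\Omega$-cut of the grounded $H$-field $\R(s)$~\cite[Section~16.3]{ADH}. For (iv), see~\cite{vdH} or~\cite{ADHmax}.

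\begin{lemma}
\label{lem:polynomial}
Let $H$ be as in \textup{(iii)}, let $a$ be an integer, and let $b\in H$ satisfy $\abs b\le s^a$. Then $\abs{b'}\le s^a$. Moreover, if $L$ is a monic linear differential operator of order $d$ over $H$, then $L\xi=b$ has a solution in $H$ with $\abs\xi\le s^{a+2d+1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:preH} with $f=b/s^a$ and $g=1/s$, we have $\abs{(b/s^a)'}\le1/s$. This gives the first claim. Next, $s^{-j}L(s^j)$ is a polynomial in $j$ of degree $d$ with leading coefficient $s^{-d}$, so its $d$-th finite difference is $d!\,s^{-d}$. Hence some $j\in\{a+d+1,\dots,a+2d+1\}$ satisfies $\abs{L(s^j)}\ge2^{-d}s^{j-d}>\abs b$. Then $L\xi-b$ has opposite signs at $\xi=\pm s^j$, and (ii) applies.
\end{proof}

We now prove Theorem~\ref{thm:realization} when $\fm=0$. In this case $K$ is a pre-$H$-field, and we embed it in an $H$-closed field $H$. Put the given solution in the form \eqref{eq:regular}. Apply \eqref{eq:cyclic} over $K$ to the operator $Q\mapsto Q'-MQ-QM^T$ on symmetric matrices. All the coefficients in \eqref{eq:cyclic} are bounded by a power of $s$. By Lemma~\ref{lem:polynomial} there is $m$ such that, for \emph{every} $\nu\in\N$, some symmetric matrix $Q$ over $H$ satisfies
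\[
  Q'-MQ-QM^T=s^{-2\nu}\Id,\qquad\abs Q\le s^{m-2\nu}.
\]
Enlarge $m$ so that $\abs Z+\abs\omega\le s^m$ and $h_i(Z)\ge s^{1-m}$. Take $\nu,N$ from Lemma~\ref{lem:correction} and fix the corresponding $Q$.

If $f\in A$ and $c_0>\abs{f(0)}$ is real, then $c_0\pm f$ are squares in $A$, so $\abs{f(x)}\le c_0$ in $K$. Since $s\abs x^2<c$, it follows that $f(x)$ differs from its Taylor polynomial of degree $2D$ by at most $s^{-D}$. The same is true for real arguments when $s$ is large. Replace the analytic coefficients in \eqref{eq:approx}--\eqref{eq:lyapunov} by these Taylor polynomials. Subject to the bounds on $Z$, $\omega$, $Q$ and $h_1$, this changes each expression by at most $s^{m'-D}$, with $m'$ independent of $D$.

For large $D$ we thus obtain finitely many algebraic differential inequalities over $\R(s)$, including $s\abs x^2<c$, with two properties. They hold for $(Z,\omega,Q)$ in $H$, and for real functions they imply \eqref{eq:approx}--\eqref{eq:lyapunov} with $\lambda=\tau$ when $\tau$ is large. Add the requirement that the $s$-component of $Z$ equal $s$. By Theorem~\ref{thm:Hclosed}(iii)--(iv), these conditions have a solution in a Hardy field, hence on a half-line. Lemmas~\ref{lem:correction} and~\ref{lem:regular} now give an exact solution of the system on a half-line. Its $s$-component has derivative $1$, so it equals $\tau$ after a translation.

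\subsubsection*{Step 4: Induction on the rational rank}

We recall some terminology from~\cite{ADH}. A valued differential field is \emph{monotone} if all logarithmic derivatives lie in the valuation ring, and \emph{spherically complete} if every nested family of closed balls has a common point. A differential field is \emph{linearly surjective} if every nonzero linear differential operator over it is onto. A monotone field is \emph{d-henselian} if its residue field is linearly surjective and every differential polynomial over the valuation ring whose reduction has degree one has a zero in that ring. A \emph{lift} is a differential subfield of the valuation ring that maps onto the residue field.

\begin{theorem}
\label{thm:valued}
Let $(K,w)$ be a monotone valued differential field with residue field $k$ of characteristic zero.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Algebraic extensions of $K$ are monotone. Every differential field extension of $k$ is the residue field of a monotone extension of $K$ with the same value group. If the derivation of $k$ is nonzero, $K$ has a spherically complete monotone extension with the same value group and residue field.
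\item If $K$ is spherically complete and $k$ is linearly surjective, then $K$ is d-henselian. If $K$ is d-henselian, every differential subfield of its valuation ring is contained in a lift.
\item Let $K$ be d-henselian, and let $E\subset K$ be a d-henselian differential subfield with the same value group and residue field. Consider finitely many conditions $w(P(y))\ge\gamma$ or $w(P(y))>\gamma$, where the $P$ are differential polynomials over $E$ in several unknowns and the $\gamma$ lie in the value group. If they have a common solution in $K$, they have one in $E$.
\end{enumerate}
\end{theorem}

For (i), see~\cite[Section~6.3 and Corollary~6.9.5]{ADH}. For (ii), see~\cite[Chapter~7]{ADH}; the proof in Section~7.1 there shows that every maximal differential subfield of the valuation ring is a lift. Part (iii) is a special case of the Ax--Kochen--Ershov principle for monotone fields. This is due to Scanlon~\cite{Scanlon} when every value is attained by a constant, and to Hakobyan~\cite{Hakobyan,Hakobyan2} in general; see also~\cite{KPC}.

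\begin{lemma}
\label{lem:linear}
Let $(K,w)$ be monotone and d-henselian. Then every linear system $y'=By+f$ has a solution in $K$. If $w(B)\ge0$, there is one with $w(y)\ge w(f)$.
\end{lemma}

\begin{proof}
Let $L$ be an operator whose coefficients have least valuation $0$, and let $b\ne0$. Conjugation by $b$ replaces $\partial$ with $\partial+b^\dagger$, and $w(b^\dagger)\ge0$. So $b^{-1}L(bY)-1$ has reduction of degree one, and $L\xi=b$ has a solution with $w(\xi)\ge w(b)$. Now use \eqref{eq:cyclic}. If $w(B)\ge0$, lift a cyclic vector of the reduced system; then all operators in \eqref{eq:cyclic} have coefficients in the valuation ring.
\end{proof}

\begin{lemma}
\label{lem:complete}
Every tame field $K$ embeds in a real closed, spherically complete tame field of the same rational rank whose residue field is linearly surjective.
\end{lemma}

\begin{proof}
Embed $\cO/\fm$ in an $H$-closed field $H$. Let $k'$ be the quotient of the ring of elements of $H$ bounded by a power of $s$ by the ideal of flat elements. This real closed field contains $\cO/\fm$. By Lemma~\ref{lem:polynomial} it inherits the derivation and is linearly surjective, and by Remark~\ref{rem:descend} it is a pre-$H$-field.

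By Theorem~\ref{thm:valued}(i), $K$ has a monotone extension with residue field $k'$ and the same value group. Order it by giving $a$ the sign of the residue of $a/b$, where $b\in K$ is positive and has the same valuation as $a$. Pass to the real closure, and then to a spherically complete monotone extension with the same value group and residue field. The result is henselian, with divisible value group and real closed residue field, so it is real closed. Its valuation ring is convex and $k'$ has no nonzero flat elements, so this ring consists exactly of the elements bounded by a power of $s$.
\end{proof}

We now prove Theorem~\ref{thm:realization} by induction on the rational rank, the case of rank zero being Step~3. Let the rank be positive, and let $K$ be as in Lemma~\ref{lem:complete}. Let $w$ be the coarsest nontrivial coarsening of the valuation of $K$, with valuation ring $\cO_w\supset\cO$. Its value group $\Gamma$ is a finite-dimensional $\Q$-vector space, and we may assume $\Q\subset\Gamma\subset\R$.

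The residue field $k$ of $w$ is tame, of smaller rational rank. Both $k$ and $(K,w)$ are spherically complete~\cite[Section~3.4]{ADH}. By Theorem~\ref{thm:valued}(ii) and Lemma~\ref{lem:linear}, $k$ is linearly surjective, and so $(K,w)$ is d-henselian. Denote residues in $k$ by a bar. The induction step has three parts.

\smallskip
\emph{A lift compatible with analytic functions.} For $\zeta\in K^n$ with $w(\zeta)>0$ and $f\in A$, define
\[
  f(x+\zeta):=\sum_\alpha\partial^\alpha f(x)\,\zeta^\alpha/\alpha! .
\]
The series converges because $(K,w)$ is complete and $\Gamma\subset\R$. This defines a homomorphism $A\to\cO_w$ that obeys the chain rule.

Apply Lemma~\ref{lem:regular} to $(\bar x,\bar s)$ in $k$, obtaining $\bar Z,\bar\omega,F,g$ and the ideal $\fP$. Choose representatives $Z_0,\omega$ in $\cO_w$, with $x_0=x$. The errors $p_0'-F(Z_0,\omega)$ and $g(Z_0)$ have valuation at least some $\gamma>0$. The linearization at $Z_0$ has coefficients in $\cO_w$, and $\det g_q$ is a unit. By Lemma~\ref{lem:linear}, it can be solved without loss of valuation. Newton's iteration with this fixed linearization gains $\gamma$ at each step. It therefore converges to a tuple $Z$ with residue $\bar Z$ such that $p'=F(Z,\omega)$ and $g(Z)=0$.

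As at the end of the proof of Lemma~\ref{lem:regular}, $Z$ annihilates $\fP$ and $Z'=\widetilde F(Z,\omega)$. Thus $A[Z]$ and $\omega,\omega',\dots$ generate a differential subring of $\cO_w$. The residue map is injective on it, because $\bar\omega,\bar\omega',\dots$ are algebraically independent over $A[\bar Z]$. Its fraction field therefore lies in $\cO_w$ and is contained in a lift, which we identify with $k$. Now $\bar x=x+\zeta$ for some $\zeta$ with $w(\zeta)>0$, and $f(\bar x)=f(x+\zeta)$. Re-expanding, we get
\begin{equation}
  f(x)=\sum_\alpha\partial^\alpha f(\bar x)\,(x-\bar x)^\alpha/\alpha!,
  \qquad\partial^\alpha f(\bar x)\in k,\qquad f\in A .
  \label{eq:taylor}
\end{equation}

\smallskip
\emph{A subfield of series.} Let $\gamma_1,\dots,\gamma_l$ be a basis of $\Gamma$. Choose $a_i>0$ with $w(a_i)=\gamma_i$, and let $c_i\in k$ be the residue of $a_i^\dagger$. By Lemma~\ref{lem:linear}, the equation $y'=(c_i-a_i^\dagger)(1+y)$ has a solution with $w(y)>0$. Replacing $a_i$ by $a_i(1+y)$, we have $a_i^\dagger=c_i$. For $\gamma=\sum r_i\gamma_i$ put
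\[
  e_\gamma:=\prod a_i^{r_i},\qquad c(\gamma):=\sum r_ic_i,
  \qquad\text{so that}\qquad
  (ae_\gamma)'=(a'+c(\gamma)a)\,e_\gamma .
\]
Let $E_0$ be the ring of finite sums $\sum a_\gamma e_\gamma$ with $a_\gamma\in k$. Its closure $E$ in $K$ consists of the series with finitely many terms below each bound. It is a differential subfield with value group $\Gamma$ and residue field $k$.

The field $E$ is d-henselian. Indeed, a differential polynomial over its valuation ring whose reduction has degree one has the form $LY-b+P_1(Y)$, where $L\ne0$ and $b$ are defined over $k$ and the coefficients of $P_1$ have positive valuation. Since $L$ maps each $ke_\gamma$ onto itself, it has an additive right inverse $L^{-1}$ on $E$ that does not decrease valuations. The map $y\mapsto L^{-1}(b-P_1(y))$ is then a contraction of the valuation ring of $E$, and its fixed point is a zero.

\smallskip
\emph{Construction of real solutions.} From here on, $Z,\omega,F,g,h_i$ denote the regular form of the given solution in $K$. By Lemma~\ref{lem:linear} there is a symmetric matrix $Q$ over $K$ with $Q'-MQ-QM^T=\Id$. Let $\beta_i:=w(h_i(Z))$, and let $b_i\in k$ be the residue of $h_i(Z)/e_{\beta_i}$, which is positive. Choose a positive integer $m\ge1+\max\beta_i$ and a positive $\gamma_0\in\Gamma$ such that
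\begin{equation}
  w(Z),\,w(\omega),\,w(Q)\ge1-m,\qquad w(x-\bar x),\,w(s-\bar s)\ge\gamma_0 .
  \label{eq:size}
\end{equation}
Take $\nu,N$ from Lemma~\ref{lem:correction}. Then also
\begin{equation}
\begin{gathered}
  w(h_i-b_ie_{\beta_i})>\beta_i,\qquad w(p'-F)>N,\qquad w(g)>N,\\
  w\bigl(\det g_q\,(Q'-MQ-QM^T-\Id)\bigr)>m .
\end{gathered}
\label{eq:errors}
\end{equation}
The expressions in \eqref{eq:errors} are polynomials with coefficients in $A$. Replace each coefficient by the series \eqref{eq:taylor} truncated at degree $D$. Under \eqref{eq:size}, the resulting error has valuation at least $D\gamma_0-m'$, with $m'$ independent of $D$. Fix $D$ so that this exceeds $N+m$.

Regard \eqref{eq:size} and the truncated \eqref{eq:errors} as conditions on unknowns $Z,\omega,Q$. They are of the type in Theorem~\ref{thm:valued}(iii), and they have a solution in $K$. Hence they have one in $E$, and then, by continuity, one in $E_0$. Its components are finite sums $\sum a_\gamma e_\gamma$. Substituting these sums, we find that the conditions amount to the vanishing of finitely many polynomials in $\bar s,a_\gamma,a_\gamma',\bar x',\bar s',b_i,c_i$ whose coefficients are elements of $A$ evaluated at $\bar x$. Together with $b_i>0$, they form a system that has a solution in $k$. By the induction hypothesis there is $T_0$ such that this system has a real solution on $J:=[T_0,T]$ for every $T>T_0$. Increasing $T_0$, we may assume $\abs{\bar x}\le\rho/4$ on $J$.

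Fix $T>T_0+2$ and such a real solution. For $\eta>0$, replace $e_\gamma$ in the finite sums by the real function
\[
  \eta^\gamma\exp\int_{T_0}^\tau c(\gamma).
\]
This respects products and derivatives, so we obtain $C^1$ functions $Z_0,\omega,Q_0$ on $J$ for which the same terms cancel. The Taylor remainders are $O(\eta^{D\gamma_0-m'})$. Consequently, as $\eta\to0$, uniformly on $J$,
\begin{gather*}
  \abs{Z_0}+\abs\omega+\abs{Q_0}=O(\eta^{1-m}),\qquad x_0\to\bar x,\qquad s_0\to\tau,\qquad h_i(Z_0)\ge\eta^m,\\
  \abs{p_0'-F}+\abs g=o(\eta^N),\qquad Q_0'-MQ_0-Q_0M^T\to\Id .
\end{gather*}
For the last limit we used $(\det g_q)^2=h_1\ge\eta^m$. For small $\eta$, Lemma~\ref{lem:correction} applies with $\lambda=1/\eta$ and $Q=\eta^{2\nu}Q_0$. By Lemma~\ref{lem:regular}, the resulting function satisfies the original system on $J$. Since $s'=1$ and $\abs{s-\tau}<1$, a translation gives a real solution on $[T_0+1,T-1]$. As $T_0$ does not depend on $T$, this completes the proof of Theorem~\ref{thm:realization}, and with it the proofs of Theorems~\ref{thm:three}, \ref{thm:odd} and~\ref{thm:brunella}.

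\appendix

\section{Proof of Lemma~\ref{lem:correction}}
\label{sec:correction}

The exponents $m_1,m_2,m_3$ below depend on $m$ and on the system \eqref{eq:regular}, but not on $\nu$. Constants, including those that depend on $\nu$, are absorbed by increasing $\lambda_0$. By \eqref{eq:approx}, the $Z$-derivatives of $F,g,h_i$ of order at most two are bounded by $\lambda^{m_1}$ within distance $\rho/2$ of $Z_0$. We may assume the same bound for $g_q(Z_0)^{-1}$ and $M$.

We first solve $\phi'-M\phi=f$ by duality. For a smooth $\psi$ with compact support in the interior of $J$, put $\mathcal L\psi:=-\psi'-M^T\psi$. Then
\[
  (\psi\cdot Q\psi)'=\psi\cdot(Q'-MQ-QM^T)\psi-2\,\psi\cdot Q\mathcal L\psi .
\]
Integrating and using \eqref{eq:lyapunov}, we get
\[
  \norm{\lambda^{-\nu}\psi}_{L^2}\le4\norm{\lambda^{m-\nu}\mathcal L\psi}_{L^2}.
\]
Hence, for continuous $f$ with $\lambda^{\nu+1}f$ bounded, the functional $\lambda^{m-\nu}\mathcal L\psi\mapsto\int f\cdot\psi$ is well defined and has norm at most $4\norm{\lambda^\nu f}_{L^2}$. The Riesz theorem gives a solution of $\phi'-M\phi=f$, depending linearly on $f$, with
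\[
  \norm{\lambda^{\nu-m}\phi}_{L^2}\le4\norm{\lambda^\nu f}_{L^2}\le4\norm{\lambda^{\nu+1}f}_{L^\infty}.
\]
It is of class $C^1$. The equation and the bound $\abs{\lambda'}\le\lambda$ then control the $H^1$ norm of $\lambda^{\nu-m-m_1-1}\phi$ by a constant times the right-hand side. Since $J$ has length at least $1$, the Sobolev inequality yields
\[
  \norm{\lambda^{\nu-m_2}\phi}_{L^\infty}\le\norm{\lambda^{\nu+m_2}f}_{L^\infty}.
\]

The full linearization of \eqref{eq:regular} at $Z_0$ is $\mathcal D\phi:=(\phi_p'-F_Z\phi,\ g_Z\phi)$, where $\phi=(\phi_p,\phi_q)$. The equation $\mathcal D\phi=(f_1,f_2)$ is equivalent to
\[
  \phi_q=g_q^{-1}(f_2-g_p\phi_p),\qquad\phi_p'-M\phi_p=f_1+F_q\,g_q^{-1}f_2 .
\]
So $\mathcal D$ has a linear right inverse $\mathcal S$, and for some $m_3>m_1$,
\[
  \norm{\mathcal Sf}_*\le\norm{\lambda^{\nu+m_3}f}_{L^\infty},
  \qquad\text{where}\quad\norm\phi_*:=\norm{\lambda^{\nu-m_3}\phi}_{L^\infty}.
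\]

For $Z=Z_0+\phi$, the equations in \eqref{eq:regular} read $\mathcal D\phi=f_0+R(\phi)$, where $\abs{f_0}\le\lambda^{-N}$, $R(0)=0$ and
\[
  \abs{R(\phi)-R(\tilde\phi)}\le\lambda^{m_3}\bigl(\abs\phi+\abs{\tilde\phi}\bigr)\abs{\phi-\tilde\phi}.
\]
Choose $\nu:=4m_3+m+1$ and $N:=\nu+m_3+1$. On the continuous functions with $\norm\phi_*\le1$, the map $\phi\mapsto\mathcal S(f_0+R(\phi))$ has Lipschitz constant at most $2\lambda_0^{4m_3-\nu}\le1/2$, and $\norm{\mathcal Sf_0}_*\le1/2$. It therefore has a fixed point. This satisfies $\abs\phi\le\lambda^{m_3-\nu}<\rho/2$, and
\[
  h_i(Z)\ge\lambda^{-m}-\lambda^{m_1+m_3-\nu}>0 .
\]
Finally, $p$ is $C^1$ by construction, and $q$ is $C^1$ by the implicit function theorem. \qed

\end{document}
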